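\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}\newcommand{\nn}{\mathbf n}\newcommand{\uu}{\mathbf u}
\newcommand{\g}{\mathfrak g}\newcommand{\s}{\mathfrak s}\newcommand{\ft}{\mathfrak t}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\re}{Re}

\title{The isospectral problem for convex rational polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a convex rational polygon with sufficiently many sides is determined, among convex rational polygons, by its Dirichlet spectrum and also by its Neumann spectrum. Nothing is assumed about its side lengths, its symmetries or its length spectrum. The proof applies differential Galois theory to the singularities of the wave trace, and obtains from them the traces of a Lie algebra generated by the diffractive geodesics.
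\end{abstract}

\maketitle

\section{Introduction}

A polygon is \emph{rational} if each of its angles has the form $\pi p/q$. When $p/q$ is in lowest terms we call $p$ the \emph{numerator} of the angle.

\begin{theorem}\label{main}
Let $P$ be a convex rational polygon which has either
\begin{enumerate}
\item[(a)] at least $10^5$ sides, or
\item[(b)] four angles with numerators at least $10^5$, no two of which are in a ratio $i/j$ with $1\le i,j\le5$.
\end{enumerate}
If a convex rational polygon $P'$ has the same Dirichlet spectrum as $P$, or the same Neumann spectrum, then $P'$ is congruent to $P$.
\end{theorem}

Part (a) answers Kac's question for convex rational $n$-gons for all but finitely many $n$. Part (b) applies to every $n\geq4$. In both parts the side lengths are arbitrary. Without convexity of $P'$ we obtain a partial converse to the tiling construction of isospectral drums.

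\begin{theorem}\label{tile}
Let $P$ be as in Theorem \ref{main}, and let $P'$ be any rational polygon isospectral to it. Then $P$ and $P'$ are tiled by successive reflections of the same convex polygon.
\end{theorem}

The difficulty is that many closed diffractive geodesics can have the same length, and the wave trace sees only their sum. We write this sum exactly as a combination of exponential periods. An identity between such periods remains true after Stokes operators are applied to it. With the help of one very long geodesic, these operators isolate a prescribed sequence of segments, up to commutators. This produces a trace identity on a finite-dimensional Lie algebra. When two vertices have large numerators, the relevant factor of the algebra is a full classical algebra. It follows that the unfoldings of $P$ and $P'$ cover the same translation surface, and convexity finishes the proof.

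We do not settle the problem for all convex polygons. Rationality of both polygons is used throughout, and polygons satisfying neither (a) nor (b) are not covered. The constant $10^5$ has not been optimized.

\section{Background}

Kac \cite{Ka} asked whether the spectrum determines a plane domain. The counterexamples of Gordon, Webb and Wolpert \cite{GWW} are non-convex rational polygons. Convex counterexamples exist in dimension at least four \cite{GW}, while the question for convex polygons is still listed as open in \cite{CK}; see also \cite[\S6]{DG}.

Positive results have concerned special families. Triangles were treated by Durso \cite{Du} and by Grieser and Maronna \cite{GM}, parallelograms and regular polygons by Lu and Rowlett \cite{LR}, and semi-regular polygons by Enciso and G\'omez-Serrano \cite{EG}. The closest work is that of Hezari, Lu and Rowlett on non-obtuse trapezoids \cite{HLR1,HLR2}. They combine heat invariants with Hillairet's formulas \cite{Hi} for the leading singularities at a few short orbits. From \cite{HLR1} we take the idea of working on the double and studying the reflected term of the trace.

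We need every order of every singularity, so we start from the multiple diffraction series of \v S\v tov\'\i\v cek \cite{St} and of Hannay and Thain \cite{HT}. Giraud \cite{Gi} used this series to study known isospectral pairs. Attaching Stokes matrices to saddle connections is familiar from \cite{KS}. Proposition \ref{graded} is an elementary analogue of the fact that a Hodge grading normalizes the monodromy group.

The invariants are described in \S\ref{inv} and established in \S\ref{proofs}. The theorems are proved in \S\ref{final}.

\section{Spectral invariants of rational polygons}\label{inv}

\subsection{Frames and saddle connections}
Choose an even $N$ and place all polygons under discussion so that their sides have directions in $\frac\pi N\Z$. Let $\sigma$ be the involution of the double $2P$. A \emph{frame} is a unit tangent vector of $2P$, or a direction at a vertex, whose angle with the sides lies in $\frac\pi N\Z$. The frames at regular points form a translation surface on which each frame points east. Its completion $M(P)$ is a finite union of rotated copies of the unfolding of $P$. A point of cone angle $2\pi p$ carries $p$ frames, and we call $p$ its \emph{order}.

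Let $\rho$ rotate frames by $\pi$. Put $\tau=\rho^2$ and $D=\rho^{-1}-\rho$, and fix an even $b$ with $\tau^b=1$. Let $W(P)$ be the image of $1-\tau$ on functions of frames. It is finite-dimensional, since $\tau$ fixes the frames at regular points.

A \emph{letter} is a pair $v=(|v|,\varphi)$ with $|v|>0$ and $\varphi\in\R/2\pi b\Z$. It is a lift of a plane vector, also denoted $v$. We put $\bar v=(|v|,-\varphi)$. Define a permutation $T_v$ of the frames as follows: turn by $\varphi$, travel the distance $|v|$ passing to the left of any vertex on the way, and turn the backward direction by $-\varphi$. Define $T'_v$ in the same way, passing to the right. Then $T_v^t=T'_v$ and $\sigma T_v\sigma=T'_{\bar v}$. Changing sides at one vertex at a time gives
\begin{equation}\label{tel}
T_v-T'_v=\sum_{u+w=v}T'_uDT_w,
\end{equation}
where $u,w$ have the same $\varphi$ as $v$.

On $W(P)$ put $X_v=DT_v$. For fixed $\varphi$ define formal series
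\[
S_\varphi=1+\sum_v x^{|v|}X_v,\qquad \log S_\varphi=\sum_v x^{|v|}L_v .
\]
By \eqref{tel}, $S_\varphi^{-1}=1-\sum x^{|v|}DT'_v$. Hence
\begin{equation}\label{sym}
\sigma L_v\sigma=-L_{\bar v},\qquad DL_v^tD^{-1}=-L_v,\qquad \rho^{-1}L_{(r,\varphi)}\rho=L_{(r,\varphi+\pi)}.
\end{equation}
Thus the $L_v$ are infinitesimally symplectic for the form $\langle D^{-1}\cdot,\cdot\rangle$, which $\sigma$ reverses. Only finitely many $L_v$ of bounded length are nonzero. Their vectors have coordinates in a finitely generated field $\K\subset\R$.

We have $X_v=(1-\tau)g_v$, where $g_v=\rho^{-1}T_v$ is parallel transport. So $W(M,\chi)$, $X_v$ and $L_v$ make sense for any compact translation surface $M$ with a \emph{sign system} $\chi$, that is, a local system with monodromy $\pm1$ off a finite set. They commute with pull-back under translation coverings.

\subsection{The wave trace invariants}
Let $P$ and $P'$ be rational polygons that are isospectral for one of the two boundary conditions. They have the same area. Put $W=W(P)\oplus W(P')$ and
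\[
\Lambda(A)=\Tr_{W(P)}(\sigma A)-\Tr_{W(P')}(\sigma A),\qquad \kappa(z)=\frac1{4\pi b}\cot\frac z{2b}.
\]
With $z_j=\varphi_j+is_j$, define
\begin{equation}\label{F}
F_\ell(k)=\sum_{n}\frac1n\sum_{|v_1|+\dots+|v_n|=\ell}\Lambda(L_{v_n}\cdots L_{v_1})
\int_{\R^n}e^{-k\sum|v_j|\cosh s_j}\,\kappa(z_n+z_1)\prod_{j<n}\kappa(z_j-z_{j+1})\,ds .
\end{equation}
If poles lie on the contours, we displace the $\varphi_j$ by small, independent, identically and symmetrically distributed amounts and take the average.

\begin{prop}\label{trace}
If $\ell^2\notin\K$, then $F_\ell$ equals a finite linear combination of \emph{rotation terms}. These are integrals as in \eqref{F} with $\kappa(z_n+z_1)$ replaced by $\kappa(z_n-z_1+\alpha)$, $\alpha\in\R$.
\end{prop}

Let $\g\subset\mathfrak{gl}(W)$ be the complex Lie algebra generated by the $L_v$. It is defined over $\mathbb Q$. An element $Y$ has \emph{weight} $x$ if $\tau Y\tau^{-1}=xY$, and $L_{v,x}$ denotes the component of $L_v$ of weight $x$. Write $\tau=e^{2\pi iQ}$ with the spectrum of $Q$ in $(0,1)$. We say that $Y$ has \emph{degree} $d$ if $[Q,Y]=dY$.

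\begin{prop}\label{graded}
The algebra $\g$ is graded by degree and is closed under adjoints for the inner product $\langle|D|^{-1}\cdot,\cdot\rangle$. In particular $\g$ is reductive, $W$ is a semisimple module, and every ideal of $\g$ is graded.
\end{prop}

The next proposition contains the new spectral invariants.

\begin{prop}\label{lie}
Let $\s$ be a simple ideal of $\g$. Suppose that
\begin{enumerate}
\item[(i)] the directions of those $v$ for which some $L_{v,x}$ with $x\ne\pm1$ has a nonzero $\s$-component are dense;
\item[(ii)] there are $L_v$, $L_w$ with nonzero $\s$-components and $|v|/|w|\notin\K$.
\end{enumerate}
Then $\Lambda$ vanishes on $\s$.
\end{prop}

\subsection{The primitive quotient}
We use M\"oller's theorem \cite[Theorem 2.6]{Mo}. A connected translation surface that does not cover a torus has a translation covering onto a \emph{primitive} surface, one that covers no surface of smaller genus. This surface and the covering are unique.

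\begin{prop}\label{hom}
Let $M_0$ be primitive of genus at least two, let $M_1$ be connected, and let $\Sigma=-\Sigma$ be an open sector. Suppose that a nonzero map $u:W(M_0,\chi_0)\to W(M_1,\chi_1)$ commutes with $\tau$ and with all $L_v$, $v\in\Sigma$. Then there is a translation covering $\pi:M_1\to M_0$ with $\chi_1\cong\pi^*\chi_0$, and $u$ is a multiple of $\pi^*$.
\end{prop}

\section{Proofs of Propositions \ref{trace}--\ref{hom}}\label{proofs}

We write $\nn(z)=(\cos z,\sin z)$, so that $|v|\cosh s=v\cdot\nn(\varphi+is)$.

\begin{proof}[Proof of Proposition \ref{trace}]
\emph{Step 1: the Green function.} For large $k$, the kernel of $(\Delta+k^2)^{-1}$ on $M(P)$ is
\[
G(a',a)=\frac1{4\pi}\sum_{n\ge0}\sum_{v_0,\dots,v_n}\langle\rho T_{v_n}DT_{v_{n-1}}\cdots DT_{v_0}a,a'\rangle
\int e^{-k\sum|v_j|\cosh s_j}\prod_{j<n}\kappa(z_j-z_{j+1})\,ds .
\]
Here $0\le\varphi_0<2\pi$, and $\re z_{j+1}=\re z_j+0$ when $\varphi_{j+1}=\varphi_j$. This is the series of \cite{HT}. We check it because collinear segments matter here.

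The number of chains grows at most exponentially with their length, and convolution with $\kappa$ is uniformly bounded on $L^2$ between the exponential weights. So the series converges. Each term solves the equation in $a'$, except on rays that prolong a segment past a vertex. On such a ray let $f^\pm$ be the sum of everything preceding the last segment, evaluated at $\re z_n=\varphi\pm0$. The Plemelj formula gives $f^-=(1+\sum x^{|v|}DT_v)f^+$ with $x=e^{-k\cosh s_n}$. The limits of $G$ from the left and from the right are the integrals of $\sum x^{|v|}\rho T_vf^+$ and $\sum x^{|v|}\rho T'_vf^-$, and these agree by \eqref{tel}. The cancellation persists if the integrand is multiplied by a holomorphic function of $z_n$, so derivatives agree as well.

Since $\sum_{j \bmod b}\tau^jD=0$, summing over the lifts of the first or last segment makes the adjacent kernel decay like $e^{-|s|/b}$. Hence $G$ is bounded at the vertices, and so it is the Green function.

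\emph{Step 2: runs.} A \emph{run} is a maximal string of consecutive letters with the same $\varphi$. By Step 1, the sum over final runs is unchanged if we use $T'$ and the opposite displacements. Reversing paths gives the same statement for initial runs.

In a run between two vertices we may replace each $X_v$ by $L_v$, provided that we average over the order of the contours. Indeed, restoring the original order produces residues that merge consecutive letters. A given block of $r$ letters can merge only if it is in reverse order, which has probability $1/r!$. The merged letters therefore add up to $\exp(\log S_\varphi)-1$.

\emph{Step 3: the trace.} The integral over $P$ of the regular part of its Green function is a spectral invariant, being the Laplace transform of the heat trace less its area term. By the method of images it is a fixed combination of the integrals $\int G(ha,a)\,da$, where $h$ is $\sigma$ or a rotation of the frames. The other reflections that contribute are conjugate to $\sigma$, and the coefficient of $\sigma$ is nonzero. We read the next identities after inverting the Laplace transform in $k$. A chain of length $\ell$ is then supported in $t\ge\ell$, so all sums are locally finite.

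In a local coordinate $\xi$ for $a$, the integrand depends on $\xi$ through $e^{k\xi\cdot m}$, where $m=\nn(z_0)-\nn(z_n^h)$. Here $z^\sigma=-z$, and $z^h=z+\alpha$ for a rotation. Multiplying the integrand by $m/(k\,m\cdot m)$ gives a vector field with divergence $G(ha,a)$. We leave out the terms with $h=1$ and $n=0$, which come from cylinders.

The jumps along rays cancel as before. At distance $r$ from a vertex the field is $O(r^{-1+1/b})$, apart from chains of length $O(r)$, which contribute a multiple of $k^{-2}$. It remains to add the jumps across the lines where the pole $z_0=z_n^h$ meets the contours. On these lines the chain closes up smoothly at $a$. The normal component of the residue of the multiplier is $k^{-1}\cosh s_0$.

Suppose that the chain has a corner, meaning that $\varphi_j\neq\varphi_{j+1}$ for some $j$. The poles on the contours are then given by independent linear forms, so the new pole can be crossed separately from the others. By Step 2 the two one-sided limits differ only by its residue, and the initial and final runs can be given matching conventions and joined. Integration over the position of $a$ yields the factor $k^{-1}\sum|v_j|\cosh s_j$. For $h=\sigma$, the difference between the contributions of $P$ and $P'$ at length $\ell$ is thus $-F_\ell'/2k$. Rotations give rotation terms in the same way. Chains without a corner, and cylinders, have $\ell^2\in\K$.

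\emph{Step 4: separating lengths.} Every contribution of length $\ell$ is smooth for $t>\ell$. To see this, integrate by parts along $\sum s_j\partial_{s_j}$, which is tangent to the poles on the contours. For the terms with a corner, put $y_j=\sinh(s_j/2)$. The phase becomes $\ell+2\sum|v_j|y_j^2$, and the amplitude is a real-analytic function times a homogeneous distribution. So for $t>\ell$ their inverse transform is $(t-\ell)^{-1}$ times an analytic function of $\sqrt{t-\ell}\in[0,\infty)$. If $\ell^2\notin\K$, isospectrality makes the total of these terms smooth across $t=\ell$. It vanishes for $t<\ell$, and hence identically.
\end{proof}

\begin{proof}[Proof of Proposition \ref{graded}]
By \eqref{sym}, $\g$ is stable under conjugation by $\rho$ and under
\[
Y\mapsto Y^\dagger=(1-\tau)\bar Y^t(1-\tau)^{-1}=-\rho\bar Y\rho^{-1}.
\]
Since $1-\tau=-ie^{i\pi Q}|D|$, we have $Y^\dagger=e^{i\pi Q}Y^*e^{-i\pi Q}$. The elements of weight $1$ therefore form a self-adjoint subalgebra. Choose a self-adjoint Cartan subalgebra $\mathfrak h$ of it.

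Let $Y\in\g$ be an eigenvector of $\mathfrak h$ of weight $e^{2\pi id}$, with $0<d<1$. Write $Y=Y_++Y_-$, with degrees $d$ and $d-1$. The two parts have orthogonal supports and orthogonal ranges, and $Y^\dagger$ is a multiple of $Y_+^*-Y_-^*$. Put $a_\pm=[Y_\pm,Y_\pm^*]$. Then $a_+-a_-=[Y,Y_+^*-Y_-^*]$ commutes with $\mathfrak h$, so it lies in $\mathfrak h$ and acts on $Y_+$ and $Y_-$ by the same scalar $\lambda$. Taking traces,
\[
\lambda\|Y_+\|^2=\|a_+\|^2-\Tr a_+a_-,\qquad \lambda\|Y_-\|^2=\Tr a_+a_--\|a_-\|^2 .
\]
Now $\Tr a_+a_-=-\|Y_+Y_-\|^2-\|Y_-Y_+\|^2\le0$, and a nonzero nilpotent operator is not normal. So $Y_+\ne0$ gives $\lambda>0$, while $Y_-\neq0$ gives $\lambda<0$. Thus $Y$ has a single degree, and $Y^*\in\g$. The centre consists of normal operators and so has degree zero. The remaining claims follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lie}]
\emph{Step 1: residues.} Group the terms of \eqref{F} according to the collection of plane vectors $v_1,\dots,v_n$, taken up to order and up to $v_j\mapsto\bar v_j$. After changes of variable, each group becomes a nonzero multiple of
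\[
\int_c e^{-k\Phi}\Omega,\qquad \Phi=\sum v_j\cdot\nn(z_j).
\]
Here $c$ is the averaged product of vertical contours. The form $\Omega$ is a sum over orders, reflections and lifts. It is rational on the torus $(\C/2\pi b\Z)^n$, with poles on the arrangement $z_i\equiv\pm z_j \pmod{2\pi}$.

Consider a point of $(2\pi\Z)^n$. By changing the lifts $v_j$ we may take it to be the origin. Put $L_j^+=L_{v_j}$ and $L_j^-=L_{\bar v_j}$. The part of $\Omega$ of lowest degree there is a multiple of
\[
R(L_1,\dots,L_n)=\sum\frac{\Lambda(L_{i_n}^{\epsilon_n}\cdots L_{i_2}^{\epsilon_2}L_1)}
{(z_1-\epsilon_2z_{i_2})(\epsilon_2z_{i_2}-\epsilon_3z_{i_3})\cdots(\epsilon_nz_{i_n}+z_1)},
\]
summed over orders and signs. By \eqref{sym}, its residue at $z_1=\epsilon z_j$ is $R([L_j^\epsilon,L_1],\dots)$ with $L_j$ omitted. Also $R(L)=\Lambda(L)/2z_1$. So the iterated residues in which $z_1$ absorbs the other variables one by one are, up to a constant,
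\begin{equation}\label{dynkin}
\Lambda\bigl(\ad L_{i_n}^{\epsilon_n}\cdots\ad L_{i_2}^{\epsilon_2}\,L_1\bigr).
\end{equation}
If all these numbers vanish, then $R=0$ by induction, because $R$ has simple poles and decays in $z_1$. In that case every period of $\Omega$ on a cycle near the point vanishes, as one sees by shrinking the cycle. Any of the letters may play the role of $L_1$.

\emph{Step 2: Stokes operators.} For each group, and each rotation term, let $H$ be the rapid decay homology of the complement of the arrangement. It is the solution space of a differential system in $k$ over $\C(k)$ \cite{Hien}. It is graded by \emph{exponents} $t$, corresponding to the behaviour $e^{-kt}$ at infinity, and $c$ has exponent $\ell$. Let $\Delta_\omega$ be the component of the logarithm of a Stokes operator that lowers exponents by $\omega\in\R\setminus\{0\}$. By Ramis's theorem \cite[Chapter 8]{PS}, the $\Delta_\omega$ lie in the Lie algebra of the differential Galois group. So they commute with maps between such systems. Moreover, \emph{the identity in Proposition \ref{trace} remains true if one polynomial in the $\Delta_\omega$ is applied to all its cycles}.

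For one variable and no poles, with $\Phi=v\cdot\nn(z)$, the system is a sum of Bessel equations. There is one thimble at each point $\varphi+\pi j$, with exponent $(-1)^j|v|$. The operators $\Delta_{\pm2|v|}$ send a thimble of exponent $\pm|v|$ to the sum of its two neighbours, up to sign. Hence
\[
h_r=[\Delta_{-2r},\Delta_{2r}]
\]
is zero unless $r=|v|$. For $r=|v|$ it acts on the thimbles of exponent $|v|$ as $\pm(2+y+y^{-1})$, where $y$ is the shift by $2\pi$.

On a flat of the arrangement some variables are \emph{frozen} at multiples of $\pi$, and the others form \emph{clusters} with one free variable each. There $\Phi=\text{const}+\sum w\cdot\nn(z_w)$, where the vector $w$ of a cluster is the sum of its suitably reflected letters. The residue exact sequences filter $H$ by flats, compatibly with the $\Delta_\omega$. The piece belonging to a flat embeds in a sum of copies of the tensor product of the one-variable systems of its clusters, multiplied by $e^{-k\,\text{const}}$. So the operators move a cycle carried by a flat only to that flat and its subflats. A cycle of exponent $t$ is carried by flats on which $t$ is a critical value of $\Phi$.

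We may ignore flats with a variable frozen at an odd multiple of $\pi$, because they contain no intersection of the poles of any single summand of $\Omega$. In a rotation term the letters of a cluster may be rotated, and no variable is ever frozen.

\emph{Step 3: absorbing one letter.} Take two variables with non-parallel vectors $V$ and $v$, where $|V|\gg|v|$, and poles only on $z\equiv z'\pmod{2\pi}$. Put $\omega=|V|+|v|-|V+v|$.

As $t$ decreases from $|V|+|v|$, the vanishing cycle is a growing real oval in $\{\Phi=t\}$. At $t=|V+v|$ it touches exactly one polar line. By the Picard--Lefschetz formula, $\Delta_\omega$ sends the product of the two thimbles to plus or minus the tube over the thimble of $V+v$ in this line. Similarly, the vanishing cycle at $t=|V|-|v|$ lies over an interval of the real $z'$-axis, which grows with $t$. It is pinched once at $t=|V+v|$, by the line whose point of contact lies within $\pi$ of the centre of the interval. Therefore $[\Delta_{\omega-2|v|},\Delta_{2|v|}]$ acts on the original product as $\Delta_\omega(\pm1\pm y^{\pm1})$, where $y$ shifts $z'$.

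Taking a commutator with $h_{|v|}$ inserts the factor $\pm(2+y+y^{-1})$. We have $\C[y^{\pm1}]=\C[y+y^{-1}]\oplus y\,\C[y+y^{-1}]$. So for each $j$ there is a Lie polynomial in the Stokes operators, lowering exponents by $\omega$, which acts as $\Delta_\omega y^j$. We say that it \emph{absorbs a prescribed lift of $v$}. It acts as a derivation on tensor products, so it ignores further free letters $w$ as long as $\omega\neq2|w|$.

The same argument applies to one variable with poles on $2\pi\Z$. It gives an operator that lowers exponents by $|V|-\re V$ and sends the thimble of $V$ to a loop around a prescribed pole.

\emph{Step 4: a long letter.} Call a word $w=\ad L_{v_n}\cdots\ad L_{v_1}$ \emph{mixed} if some ratio $|v_i|/|v_j|$ is not in $\K$. The set
\[
I=\{Y\in\g:\Lambda(wY)=0\text{ for all mixed }w\}
\]
is an ideal. By (ii), the elements $wY$ with $w$ mixed and $Y\in\s$ span $\s$. It is therefore enough to prove that $\s\subset I$.

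Suppose not. Then no element with a nonzero $\s$-component lies in $I$. By (i) there is a dense set of directions containing a vector $V$ with $L_{V,x}\notin I$ for some $x\ne\pm1$. In each of these directions take the shortest such $V$.

Finitely many mixed words suffice to define $I$. Choose a unit vector $\uu$ in the open first quadrant, outside a finite set that is determined by their total lengths and appears in Step 5. Let $V\to\infty$ through the vectors just chosen, with $V/|V|\to\uu$. For each $V$ there are a lift of $V$ and a word, of the same total length $\ell_0$ as one of those finitely many words, such that
\begin{equation}\label{nonzero}
\Lambda\bigl(\ad L_{v_n}\cdots\ad L_{v_1}(L_{V,x}+L_{V,\bar x})\bigr)\ne0 .
\end{equation}
Choose them with $n$ maximal for this $\ell_0$. Passing to a subsequence, we may assume that the word is fixed. Square roots from different square classes of $\K$ are linearly independent over $\K$. So every word of total length $\ell_0$ is mixed, and $\ell=|V|+\ell_0$ satisfies $\ell^2\notin\K$.

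Put $V_j=V+v_1+\dots+v_j$ and $t_j=|V_j|+\sum_{i>j}|v_i|$. Apply to the identity of Proposition \ref{trace} the operator
\[
\Theta=A_*A_n\cdots A_1\Pi .
\]
Here $\Pi$ is the projection onto the generalized eigenspace of $h_{|V|}$ given by $y=x^{\pm1}$; its eigenvalue is nonzero. The operator $A_j$ absorbs a lift of $v_j$ into $V_{j-1}$, and $A_*$ sends the thimble of $V_n$ to a loop. The successive exponents are $\ell,t_1,\dots,t_n,\re V_n$.

\emph{Step 5: the surviving terms.} A term survives only along a chain of flats $F_0\supset F_1\supset\dots\supset F_n\supset F_*$ with these critical values, where $F_0$ has a cluster with a vector $V'$ of length $|V|$. As the critical value on $F_0$ is $\ell$, the letters of this cluster are parallel. The other letters have total length $\ell_0$, so they range over a fixed finite set.

While the long cluster is not frozen, all critical values are $\pm|V|+O(1)$. It must therefore be frozen on $F_*$, which eliminates the rotation terms. Moreover $\re V'=\re V+O(1)$, so after a reflection $V'=V+O(1)$. For $j\le n$ the cluster is then not frozen on $F_j$, and
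\[
|V'+w_j|+e_j=t_j ,
\]
where $w_j$ and $e_j$ lie in fixed finite sets. Subtracting $|V|$ and passing to the limit gives
\[
(w_j-v_1-\dots-v_j)\cdot\uu=\sum_{i>j}|v_i|-e_j .
\]
For all but finitely many $\uu$, this forces $w_j=v_1+\dots+v_j$ and $e_j=\sum_{i>j}|v_i|$. We also require that $\uu$ be parallel to no letter of length at most $\ell_0$. Then $|V'|=|V|$ and $|V'+v_1|=|V+v_1|$ give $V'=V$.

The letters that join the cluster at stage $j$ have sum $v_j$, so their total length is at least $|v_j|$. Only $\ell_0=\sum|v_j|$ is available. Hence, for large $V$, \emph{a surviving collection is obtained from $V,v_1,\dots,v_n$ by cutting each vector into parallel pieces}. All its letters are absorbed, and $\Theta c$ is a sum of cycles near points of the kind considered in Step 1.

\emph{Step 6: conclusion.} Decompose $\Omega$ according to the weights of its letters. This is its decomposition under the shifts $z_j\mapsto z_j+2\pi$, which commute with $\Theta$. Because of $\Pi$, only those components contribute in which the pieces of $V$ have total weight $x^{\pm1}$.

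If $V$ has been cut, one of its pieces has weight different from $\pm1$. That component lies in $I$, by the minimality of $V$. Taking it as $L_1$ makes all the numbers \eqref{dynkin} vanish. If $V$ has not been cut but some $v_j$ has, these numbers vanish by the maximality of $n$. By Step 1, neither kind of term contributes.

Only the collection $V,v_1,\dots,v_n$ itself remains. Each stage must absorb exactly one letter, so cycles on any smaller flats die later. Stage $j$ is therefore computed by Step 3. If some of the vectors are equal or are mirror images there are several chains of flats, but these are exchanged by symmetries of $\Phi$ and contribute equally. Choosing the lifts in the $A_j$ and $A_*$, we obtain a nonzero multiple of \eqref{nonzero}. The identity says that it is zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hom}]
Put $W_{01}=W(M_0,\chi_0)\oplus W(M_1,\chi_1)$, and measure lengths by any norm on the plane. Let $g$ be a word in the $g_v$ and $\tau^{\pm1}$ of total length at most $R$. We claim that its compression to $W_{01}$ is a polynomial in $\tau$ and the $X_v$ with $\|v\|\le R$.

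To see this, slide the first corner of the path along the second segment. On $W_{01}$ the transport changes only when the first segment meets a singular point. Each change has the form $g'X_v$, where $g'$ is shorter than $g$ by at least $\|v\|$. The claim follows by induction on the length and on the number of segments.

By \cite{KMS}, for almost every direction the surface $M_0$ has bounded diameter along a sequence of times tending to infinity in the Teichm\"uller flow that contracts this direction. Choose such a direction in $\Sigma$, parallel to no saddle connection, and let $\|\cdot\|_j$ be the corresponding norms. For fixed $R$ and large $j$, every saddle connection with $\|v\|_j\le R$ lies in $\Sigma$.

Fix a nonprincipal ultrafilter. The sequences of words of bounded $j$-length form a group $\mathcal G$. It acts unitarily on $\ell^2$ of the ultrapower of the set of frames of $M_0\sqcup M_1$, and $u$ commutes with all its compressions to $W_{01}$. Their commutant is spanned by unitary operators $u'$, and each of these extends to an intertwiner by $gf\mapsto gu'f$. So $u$ extends to a bounded operator $U$ commuting with $\mathcal G$.

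Take singular frames $a$ on $M_0$ and $a'$ on $M_1$ with $U(a',a)\ne0$. Let $Z$ be the connected branched cover of $M_0$ and $M_1$ swept out by transporting the pair $(a,a')$ along all paths. The entries of $U$ have constant modulus on each $\mathcal G$-orbit, and its columns have bounded norm. Hence there is $d$ with the following property: for every $R$ and suitable $j$, the ball of $j$-radius $R$ about $(a,a')$ in $Z$ has at most $d$ points over each regular point of $M_0$. Every ball in $Z$ of radius $\operatorname{diam}_jM_0$ maps onto $M_0$, so the large ball cannot contain $d+1$ disjoint ones. Taking $R$ large shows that $Z$ has finite degree.

By M\"oller's theorem, $Z$ is the graph of the unique covering $\pi:M_1\to M_0$. This graph has bounded $j$-diameter. Invariance of $U$ along it identifies $\chi_1$ with $\pi^*\chi_0$, and $u$ with a multiple of $\pi^*$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{tile}}\label{final}

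Let $P$ satisfy (a) or (b). Its unfolding does not cover a torus, since otherwise its angles would all lie in $\frac\pi4\Z$ or all in $\frac\pi6\Z$. Let $M_0$ be the primitive quotient of a $\sigma$-invariant component of $M(P)$. Its isometry group $\Gamma$ embeds in $O(2)$, and the reflections of the unfolding descend to $\Gamma$.

The fixed lines of the reflections in $\Gamma$ pull back to the sides of $P$ and to finitely many chords. The chords cut $P$ into $r$ convex cells, and adjacent cells are mirror images. Each cell maps isometrically onto a component of the complement of the fixed lines. We call such a cell the \emph{tile} $C$. Its stabilizer in $\Gamma$ is a group of rotations, and the orbits of this group on the vertices are the \emph{types}. A vertex of $C$ with numerator $p$ gives a point of order $p$ on $M_0$. Any rational polygon whose unfolding covers $M_0$ is tiled by reflections of $C$ in the same way.

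A \emph{fan} is a tiling whose cells share one vertex, the centre, and are glued only along the two sides $e_1,e_2$ of $C$ at that vertex.

\begin{prop}\label{fan}
\begin{enumerate}
\item[(i)] If $r\ge2$, then $C$ has trivial stabilizer, and all convex polygons tiled by $r$ copies of $C$ are fans centred at the same vertex of $C$.
\item[(ii)] There are points $y,y'\in M_0$ of order at least $p_0=6000$ and a vector $v$ such that between one and four segments with vector $v$ join $y$ to $y'$. Every path of length $|v|$ from $y$ to $y'$ made of straight pieces is a segment meeting no other vertices, except right angles of $C$.
\end{enumerate}
\end{prop}

Let $\chi$ be either trivial or the $\Gamma$-equivariant sign system obtained by assigning signs to the reflections in the sides of $C$. Suppose that $E=W(M_0,\chi)$ pulls back into $W(P)$. Let $\iota(P)$ be the trace of $\sigma$ on $\Hom_{\g,\tau}(E,W(P))$, and define $\iota(P')$ in the same way.

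\begin{prop}\label{index}
If a rational polygon $P'$ is isospectral to $P$, then $\iota(P)=\iota(P')$.
\end{prop}

We prove these two statements and then combine them.

\begin{proof}[Proof of Proposition \ref{fan}]
(i) In a convex tiling, a glued side has non-obtuse angles at both ends. The tile is not a rectangle or a triangle with all angles of the form $\pi/m$, since $M_0$ is not a torus. So $C$ has at most three non-obtuse angles and no rotational symmetry. If $C$ is not a triangle, at most two of its sides can be glued, and they are adjacent.

Suppose that $C$ is a triangle with angles $\gamma_i$, and that each of its sides is glued somewhere. Let $m_i\geq2$ be the largest number of cells at a copy of the $i$-th vertex, halved for interior copies. Then $\gamma_i\le\pi/m_i$, and so $\sum1/m_i>1$. Replace the cells by spherical triangles with angles $\pi/m_i$. The Gauss--Bonnet formula gives $r(\sum1/m_i-1)\le2$. Thus either $r\le60$ and all $m_i\le5$, or two of the $m_i$ equal $2$. In the second case, the side joining those two vertices has an acute end, where nothing more can be glued, and so $r\le4$.

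Both cases contradict (a) and (b), so $P$ is a fan. A fan of triangles cannot satisfy (b). Under (a) we have $r>60$, so every convex tiling with $r$ cells is a fan, centred at the unique smallest angle.

(ii) Call a type \emph{high} if its numerator is at least $p_0$. Suppose that there are two high types, as is the case under (b). A shortest path in $M_0$ from one type to the other folds to a shortest chord of $C$ between them. Up to the stabilizer there are at most two such chords. At most two elements of $\Gamma$ fix a given vector, so (ii) follows.

Now assume (a). A non-central vertex of $P$ whose type is not high has numerator less than $2p_0$, and so exterior angle more than $\pi/2p_0$. There are at most $4p_0$ such vertices, so some non-central type is high. Suppose that it is the only high type. Any other non-central type gives at least half as many vertices of $P$, unless it is a right angle next to the centre. That would leave $P$ with at most $12p_0+1$ sides. Also $C$ is not regular, since it has no axis of symmetry.

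Hence the vertices of $C$ are the centre, one high vertex, and one or two right angles adjacent to both. The shortest billiard paths from the high vertex to itself run along a side to a right angle and back. There are at most two of them, and (ii) follows as before.
\end{proof}

\begin{proof}[Proof of Proposition \ref{index}]
Put $\delta=10^{-3}$. By Proposition \ref{graded}, $Q$ is the sum of an element $Q_\ft$ from each simple ideal $\ft$ and an operator commuting with $\g$. By Proposition \ref{hom}, $E$ is then an irreducible $\g$-module. We call the diameter of the spectrum of $Q$, or of its part acting on a tensor factor, the \emph{width}.

\emph{Step 1: an element of large degree.} Take $y,y',v$ from Proposition \ref{fan}. Since $\tau=1$ over right angles, the blocks of $L_v$ and $X_v$ from $y$ to $y'$ coincide. Consider the entries of this block from the four lowest eigenvalues of $Q$ at $y$ to the highest one at $y'$. They are consecutive values of a nonzero sum of at most four distinct characters, so one of them is nonzero. Thus some simple ideal $\s$ acting nontrivially on $E$ has an element of degree at least $1-5/p_0>1-\delta$. With $Q_\s$ dominant, the highest root $\theta$ of $\s$ has degree greater than $1-\delta$.

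Let $U\otimes K\subset W$ be a nontrivial $\s$-isotypic component, with $U$ irreducible. Its width is less than $1$. So the $\theta$-strings in $U$ have at most two terms, the width of $U$ is less than $\deg\theta+\delta$, and the width of $K$ is less than $\delta$.

\emph{Step 2: $U$ is a standard module.} On $E$, the vectors in two-term $\theta$-strings have eigenvalues of $Q$ below $\delta$ or above $1-\delta$. The remaining weights arise from the lower ends of these strings by adding one root. The eigenvalues of $Q$ at $y$ are spaced at most $1/p_0$ apart. Hence every point of $[0,1]$ lies within $3\delta$ of the degree of a root. In particular $\s$ has more than $120$ positive roots, so it is classical of large rank.

Let $q_1\ge q_2\ge\cdots$ be the eigenvalues of $Q_\s$ on the standard module. The modules with two-term $\theta$-strings are the fundamental modules of $\mathfrak{sl}_m$ and $\mathfrak{sp}_m$, and the standard and spin modules of $\mathfrak{so}_m$. If $U$ is neither the standard module nor its dual, its width exceeds $\deg\theta$ by at least $q_2-q_{m-1}$, $2q_2$ or $q_3$ respectively. This number is then less than $\delta$. All nonnegative root degrees would lie within $2\delta$ of five numbers, which is impossible.

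\emph{Step 3: nothing acts on $K$.} Let $Y$ be one of $X_v$, $X_v^\dagger$ and $X_v+\tau^jX_v^\dagger\tau^{-j}$. It preserves the lattice of integer-valued functions, so its eigenvalues are algebraic integers. It equals $D$ times an operator of norm at most $2$, so $\|Y\|\le4$. On the top eigenspace of $Q_\s$ in $U\otimes K$ we have $Q>1-\delta$, and hence $|D|\le2\pi\delta$. The compression of $Y$ to this eigenspace has norm at most $4\pi\delta$. Consequently:

\smallskip
$(*)$ If $Y$ is the sum of an operator $Z$ on a tensor factor of $K$ and an operator on the remaining factors, then any two eigenvalues of $Z$ differ by at most $8\pi\delta$.
\smallskip

The same holds with $U\otimes K$ replaced by $E$. Suppose that a simple ideal $\ft\ne\s$ acts nontrivially on $E$. Choose $v$, shortest in its direction, such that $L_v$ has a nonzero $\ft$-component $Z$. On $E$, each of the operators $Y$ is then the sum of an element of $\ft$ and an operator on the other tensor factors.

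Let $\mu$ be a difference of two eigenvalues of this element of $\ft$. It is an algebraic integer. A Galois conjugate $\gamma\mu$ is such a difference for the ideal $\gamma\ft$. So $|\gamma\mu|\le8\pi\delta$ if $\gamma\ft\ne\s$, which holds for at least half of the $\gamma$, and $|\gamma\mu|\le8$ always. As $64\pi\delta<1$, the norm of $\mu$ vanishes. Thus $Z$, $Z^\dagger$ and $Z+\tau^jZ^\dagger\tau^{-j}$ are nilpotent, and
\[
\Tr(Z\tau^jZ^\dagger\tau^{-j})=0\quad\text{for all }j .
\]
The degrees in $\ft$ lie in $(-\delta,\delta)$, so they are distinguished by their weights. Fourier inversion in $j$ gives $\Tr Z_dZ_d^*=0$ for each homogeneous part $Z_d$, a contradiction.

So $E$ is irreducible under $\s$, and $\s$ and the isotypic component $E\otimes K\subset W$ are defined over $\mathbb Q$. On this component write $\tau=\tau|_E\otimes\tau_K$ and $L_v=L_v|_E\otimes1+1\otimes Z_v$. The copy of $E$ in $W(P)$ gives a line in $K$ on which $\tau_K=1$ and $Z_v=0$. The eigenvalues of $\tau_K$ form a Galois-stable set of roots of unity with arguments of modulus less than $2\pi\delta$, so $\tau_K=1$.

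If some $Z_v$ is nonzero, take $v$ shortest in its direction. By $(*)$, the eigenvalues of each of $Z_v$, $Z_v^*$ and $Z_v+Z_v^*$ form a Galois-stable set of algebraic integers of modulus less than $1$. They vanish, and so $Z_v=0$. Therefore $K=\Hom_{\g,\tau}(E,W)$.

\emph{Step 4: the hypotheses of Proposition \ref{lie}.} If (i) failed, $\tau^2$ would commute on $E$ with all $L_v$ in some sector, and by taking adjoints also in the opposite sector. It would be a scalar by Proposition \ref{hom}, which is false at $y$.

For (ii), consider the geodesics perpendicular to a side of $C$ at $y$. Almost all of them return to that side, and are closed by symmetry. So $y$ lies on the boundary of a cylinder, which we take maximal among those free of points where $\tau\neq1$. It is crossed by segments from $y$ to such a point, with vectors $v_m=v_0+mc$, $m\in\Z$. Since $y$ has order at least $3$, each $X_{v_m}$ is nonzero on $E$.

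The shortest $X_v$ in the direction of $v_m$ that is nonzero on $E$ equals $L_v$ there. It is not a scalar, since that scalar would be an integer of modulus at most $2\pi\delta$. So its $\s$-component is nonzero, and $|v|/|v_m|\in\K$. Finally, $|v_m|^2/|v_0|^2$ is a quadratic polynomial in $m$ with nonzero discriminant. By Hilbert's irreducibility theorem it is a non-square in $\K$ for some integer $m$. This gives (ii).

\emph{Step 5: the trace.} By Proposition \ref{lie}, $\Lambda=0$ on $\s$. By Step 2, only the isotypic components of $E$ and $E^*$ contribute to $\Lambda$. If they are distinct, the symplectic form puts them in duality and they contribute equally. Hence
\[
\bigl(\iota(P)-\iota(P')\bigr)\Tr_E(\sigma Y)=0\qquad(Y\in\s).
\]
If $E\not\cong E^*$, then $\s=\mathfrak{sl}(E)$. Since $\sigma$ is not a scalar, $\Tr_E(\sigma Y)\neq0$ for some $Y$.

If $E\cong E^*$, then $E\cong\rho E$ as $\s$-modules. By Step 3 and Proposition \ref{hom} we have $-1\in\Gamma$. This isometry defines $\rho$, and with it the symplectic form, on $E$ itself. Thus $\s=\mathfrak{sp}(E)$. The involution $\sigma$ reverses the form, so it lies in $\s$, and we take $Y=\sigma$.
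\end{proof}

\begin{proof}[Proof of Theorem \ref{tile}]
Take $\chi$ trivial. By Proposition \ref{hom}, $\iota(P)$ is the number of $\sigma$-invariant components of $M(P)$ that cover $M_0$. This number is positive, so $\iota(P')>0$. Thus a rotated unfolding of $P'$ covers $M_0$, and $P'$ is tiled by reflections of $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The areas agree, so $P'$ also consists of $r$ copies of $C$. If $r=1$ we are done. Otherwise, by Proposition \ref{fan}, both polygons are fans about the same vertex of $C$. Such a fan is unique if it closes up or if $r$ is odd. In the remaining case there are two fans, whose free radial sides are two copies of $e_1$ or two copies of $e_2$. Suppose that $P$ is the first and $P'$ the second.

Let $s_i$ be the reflection in $e_i$. The coverings of $M(C)$ by $M(P)$ and $M(P')$ come from the action of the dihedral group $\langle s_1,s_2\rangle$ of order $2r$ on the cosets of $\langle s_1\rangle$ and of $\langle s_2\rangle$. The other sides act trivially. These two permutation representations differ in one character. The first contains $\chi$, with $\chi(s_1)=1$ and $\chi(s_2)=-1$. The second contains $\chi'$, with the opposite signs.

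Since $C$ has trivial stabilizer, the components of $M(C)$ are pairwise non-isomorphic rotations of $M_0$. We may take for $M_0$ the component on which $e_1$ is horizontal and fixed by $\sigma$. Let $E=W(M_0,\chi)$. By Proposition \ref{hom}, $\chi$ contributes $1$ to $\iota(P)$. If $\chi'\not\cong\chi$ on $M_0$, then $\chi'$ contributes $0$ to $\iota(P')$. If $\chi'\cong\chi$, it contributes $-1$, because along $e_1$ the involution $\sigma$ acts on the two systems with opposite signs. All other contributions are the same for $P$ and $P'$. Thus $\iota(P)\ne\iota(P')$, contrary to Proposition \ref{index}.
\end{proof}

\end{document}
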